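\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cdet}{\operatorname{cdet}}
\newcommand{\vac}{{\rm vac}}

\begin{document}

\title{Godement-Jacquet Theory for Irregular Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

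\begin{abstract}
We extend Tate's theory of local constants to $GL_n$ in the de Rham
setting. On a critical level representation of the loop algebra with a
central character, the leading term of the Fourier transform on
$n\times n$ matrices is multiplication by the $\epsilon$-line of the
corresponding formal connection. The singularity is arbitrary. On a Hecke
eigensheaf, the same Gau\ss\ sum gives the local factor of the
Gau\ss-Manin determinant, or of the determinant of $\ell$-adic cohomology.
\end{abstract}
\maketitle

\begin{quote}
I do not know the true face of Mount Lu,\\
Only because I am standing inside the mountain.\\

\hfill{Su Shi}
\end{quote}

\section{Introduction}

Let $k$ be a field of characteristic $0$, and let $F=k((z))$ and
$\sO=k[[z]]$. A connection $\sigma$ of rank $n$ over $F$ has an
$\epsilon$-line $\epsilon(\sigma)$. For a connection on a curve, the
product of these lines is the Gau\ss-Manin determinant. Bloch and Esnault
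\cite{BE} computed this determinant for admissible connections on
$\mathbb P^1$. The general theory, which goes back to Deligne, is
developed in \cite{BBE}. In this article we show that $\epsilon(\sigma)$
is a Gau\ss\ sum over $GL_n(F)$ (theorem \ref{intro1}, made precise in
theorem \ref{main}).

The question comes from \cite{BE}, where the authors ask for local
formulas which extend Tate's abelian theory and which apply also to
$\ell$-adic sheaves. In rank one, a local constant is the integral of a
multiplicative character against an additive one:
$$
\int_0^\infty x^{s}e^{-x}\frac{dx}{x},\qquad\qquad
\sum_{x\in\mathbb F_q^\times}\chi(x)\psi(x).
$$
Over a locally compact non-archimedean field, the extension to higher rank
is due to Godement and Jacquet \cite{GJ}; see also \cite{BF}, \cite{BK}.
For an irreducible representation $\pi$ of $GL_n$ one forms the operators
\begin{equation}\label{classical}
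\int_{\ord\det g=d}\psi(\tr g)\,\pi(g)\,dg .
\end{equation}
They are scalars, and their generating series is a $\gamma$-factor. The
first non-zero term gives the conductor and the local constant. A basic
requirement on the local Langlands correspondence is that these agree with
the invariants of the Galois representation.

For connections, $\pi$ has to be replaced by a category. Let
$\widehat\g$ be the affine Kac-Moody algebra of $\g=\mathfrak{gl}_n$ at
the critical level. By Feigin and Frenkel \cite{FF}, a central character of
$\widehat\g$ is the same as an operator
\begin{equation}\label{oper}
L=\partial^n+s_1\partial^{n-1}+\dots+s_n,\qquad s_i\in F .
\end{equation}
Every connection over $F$ is of the form
$\sigma=F[\partial]/F[\partial]L$. Frenkel and Gaitsgory \cite{FG} propose
that the category attached to $\sigma$ consists of the $\widehat\g$-modules
with central character $L$. The integral \eqref{classical} becomes a
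convolution functor $\Gamma_d$ (definition \ref{gauss}). Our main theorem
says that this correspondence preserves $\epsilon$-factors.

\begin{thm}\label{intro1}
Let $M$ be a $\widehat\g$-module with central character $L$, integrable
under a congruence subgroup. Put $a=n+\Irr(\sigma)$. Then $\Gamma_dM=0$
for $d<-a$, and, up to a shift,
$$
\Gamma_{-a}M\cong M\otimes\epsilon(\sigma),
$$
functorially in $M$. If $\sigma$ has no non-zero horizontal section, then
$\Gamma_dM=0$ for every $d\neq -a$.
\end{thm}

This theorem identifies the line $\epsilon(\sigma)$. It does not treat
the connection which the line carries in an isomonodromic family. For that
we use a global argument, which works equally well in characteristic $p$.

\begin{thm}\label{intro2}
Let $\sV$ be a flat connection on a curve over a function field $K/k$, or a
lisse $\ell$-adic sheaf on a curve over a field $K$ of characteristic $p$.
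Let $\sA$ be a Hecke eigensheaf, of any level, with eigenvalue $\sV$. At a
singular point $x$ put $a={\rm rank}\,\sV+\Irr_x(\sV)$. Then
$\Gamma_d\sA=0$ for $d<-a$, and, up to shift and Tate twist,
$$
\Gamma_{-a}\sA\cong\sA\otimes\epsilon_x(\sV).
$$
Here $\epsilon_x(\sV)$ is the local factor at $x$ of the determinant of
cohomology, with its $K/k$-connection, respectively its Galois action.
\end{thm}

(See theorem \ref{global} and remark \ref{ident}.) Here the eigensheaf is
taken as given; we do not construct any. For constructions see
\cite{FGV} and \cite{Ga} in the unramified case, \cite{Fa} for regular
singularities, and \cite{HNY} for wild examples. Theorem \ref{intro1} has
no hypothesis of this kind.

For $n=1$, the de Rham form of Tate's thesis is the work of Hilburn and
Raskin \cite{HR}. In higher rank, Kamgarpour \cite{Ka} studies a conductor
defined by invariant vectors instead of Gau\ss\ sums.

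Here is the idea of the proof. The classical Capelli identity expresses
$\det(X)\det(\partial/\partial X)$ as a central element of
$U(\mathfrak{gl}_n)$. On matrices over $F$, the action of the loop algebra
by vector fields is critical on $\mathfrak{sl}_n$, but not on the scalars.
Adding a pair of fermions $b,c$ corrects this. Let $P$ be the matrix of
fields conjugate to $X$. Where $P$ is invertible, we prove
\begin{equation}\label{introcap}
c\det X=L\,(c/\det P)
\end{equation}
(proposition \ref{capelli}). The fields $c\det X$ and $c/\det P$ are free
fermions on the two sides of the Fourier transform. By \eqref{introcap},
they differ by the operator $L$. The ratio of their vacua is therefore a
determinant of $L$, and this is the $\epsilon$-line. To isolate the locus
$\ord\det X=d$, we apply an infinite product of modes of $c\det X$. An
energy count shows that this kills everything supported where the order is
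larger (lemma \ref{kill}).

The algebra generated by $\det X$ and $\det P$ was studied by Creutzig, Gao
and Linshaw \cite{CGL} in connection with $\mathcal W$-algebras. The
expression of $L$ as a column determinant is due to Chervov and Talalaev
\cite{CT}, \cite{CM}. Our proof of \eqref{introcap} adapts the familiar
exterior algebra proof of Capelli's identity. The global argument combines
Poisson summation, as in \cite{GJ}, with Deligne's device of twisting by a
very ramified character \cite{De}.

\section{Gau\ss\ Sums on the Loop Group}

We write fields as $\phi(z)=\sum\phi_rz^{-r-1}$, and put
$\phi(u)=\res u(z)\phi(z)dz$ for $u\in F$. All modules are smooth: each
vector is killed by $\phi_r$ for $r\gg0$. The translation operator of a
vertex algebra is denoted by $T$. Put $G=GL_n$ and
$K_m=1+z^mM_n(\sO)$, with $m\ge1$.

Let $W$ be the vertex algebra generated by even fields $X_{ij},P_{ij}$,
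$1\le i,j\le n$, whose only non-zero commutators are
$$
[P_{ij,r},X_{ij,s}]=\delta_{r+s,-1}.
$$
Its modules are the $\sD$-modules on $M_n(F)$.

Let $\Lambda$ be generated by odd fields $b,c$ with
$\{b_r,c_s\}=\delta_{r+s,-1}$. Every $\Lambda$-module $Z$ is canonically
$Z^\vac\otimes\Lambda$, where $Z^\vac$ is the subspace killed by $b(\sO)$
and $c(\sO)$. We grade $\Lambda=\oplus_j\Lambda_j$ so that $\Lambda_j$ has
the basis
\begin{equation}\label{wedge}
c_{i_j}\wedge c_{i_{j+1}}\wedge\cdots,\qquad
i_j<i_{j+1}<\cdots,\quad i_s=s\ \text{ for }s\gg0 .
\end{equation}
The {\it energy} of \eqref{wedge} is $\sum_s(s-i_s)\ge0$. It vanishes only
for $|j\rangle=c_j\wedge c_{j+1}\wedge\cdots$. The vacuum is $|0\rangle$.
Note that
\begin{equation}\label{energy}
c_{j-1+l}:\Lambda_j\to\Lambda_{j-1}\quad\text{changes the energy by }-l .
\end{equation}

In $B=W\otimes\Lambda$ put $J=\,:\!bc\!:$ and
\begin{equation}\label{currents}
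E_{ij}=\sum_h:\!X_{hi}P_{hj}\!:+\,\delta_{ij}J,\qquad
E'_{ij}=-\sum_h:\!X_{jh}P_{ih}\!:-\,\delta_{ij}J .
\end{equation}
By Wick's formula, each family satisfies the relations of the affine
algebra for the form $-n\tr(xy)+\tr(x)\tr(y)$. This is the critical level.
The two families commute, because the double pole coming from $W$ is
cancelled by the one coming from $J$.

Let $B_X$ and $B_P$ be the vertex algebras obtained from $B$ by inverting
$\det X$ and $\det P$ respectively (cf.\ \cite{MSV}). Both contain $B$.
Define
\begin{equation}\label{fermions}
c'=c\det X,\quad b'=b/\det X,\qquad c''=c/\det P,\quad b''=b\det P .
\end{equation}
The fields $c'$ and $b''$ lie in $B$.

Let $\sD_G$ be the vertex algebra of chiral differential operators on $G$
at the critical level \cite{AG}. It is defined by the functions on $G$ and
a copy of $\widehat\g$ acting on them through left invariant vector fields.
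It contains a second, commuting copy of $\widehat\g$, which acts through
right invariant vector fields. We use $\sD_G$-modules as our model for
$\sD$-modules on $G(F)$.

\begin{lem}\label{split}
The fields \eqref{fermions} commute with $E$ and $E'$. Each of the pairs
$(b',c')$ and $(b'',c'')$ satisfies the relations of $(b,c)$. There is a
homomorphism $\sD_G\to B_X$ which sends the coordinate matrix to $X$ and
the two copies of $\widehat\g$ to $E$ and $E'$. Its image commutes with
$b',c'$, and together with them generates $B_X$. The same holds for $B_P$,
with ${}^tP^{-1},b'',c''$ in place of $X,b',c'$.
\end{lem}

\begin{proof}
Under $E$, the fields $\det X$ and $b$ are primary of weight $\tr$, while
$\det P$ and $c$ are primary of weight $-\tr$. Under $E'$ the signs are
reversed. This gives the first assertion. The second holds because the
entries of $X$ commute with each other, as do those of $P$.

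Let $e_{ij}$ be the elementary matrices. Then $E_{ij}$ and $E'_{ij}$ act on
$X$ by $X\mapsto Xe_{ij}$ and $X\mapsto-e_{ij}X$. So $X$ and $E$ define a
homomorphism from $\sD_G$. Consider the subalgebra generated by its image
and $b',c'$. It contains $b$ and $c$, hence $J$. Multiplying $E-J$ by
${}^tX^{-1}$ gives $P$, up to a function of $X$ and $TX$. So this
subalgebra is $B_X$.

The difference between $E'$ and the image of the second copy of
$\widehat\g$ commutes with $X,E,b',c'$. It is therefore central, hence a
scalar. It has weight one when $X$ has weight zero and $P$ has weight one,
so it vanishes. The argument for $B_P$ is the same.
\end{proof}

We write $\Lambda'$ and $\Lambda''$ for the copies of $\Lambda$ generated
by $(b',c')$ and $(b'',c'')$. Expand
$$
\det X(z)=\sum_lf_lz^l .
$$

\begin{defn}
A $W$-module $N$ has {\it order $\ge d$} if $f_l$ is locally nilpotent on
$N$ for every $l<d$. It has {\it order $d$} if in addition $f_d$ is
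bijective.
\end{defn}

A Laurent series with an invertible coefficient, preceded only by nilpotent
ones, is invertible. So if $N$ has order $d$, then $N\otimes\Lambda$ is a
$B_X$-module. By lemma \ref{split},
\begin{equation}\label{restrict}
N\otimes\Lambda=N_G\otimes\Lambda'
\end{equation}
for a $\sD_G$-module $N_G$. This is $N$ regarded as a $\sD$-module on
$G(F)$. It is supported on the component $\ord\det=d$.

For a module $N$ over the currents $E,E'$ and a $\widehat\g$-module $M$,
the convolution is the semi-infinite cohomology
$$
N*M=H^{\frac\infty2+\bullet}(\g((z)),N\otimes M).
$$
It is formed using $E'$, and it is a graded $\widehat\g$-module through
$E$. It is computed by the BRST complex, whose underlying space is the
tensor product of $N\otimes M$ with a fixed vector space. Hence it turns
short exact sequences in $N$ into long ones, and it commutes with filtered
colimits.

Let $\delta_m$ be the delta function of $K_m$. This is the irreducible
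$\sD_G$-module generated by one vector, subject to the relations that
$z^m\g[[z]]$ and the ideal of $K_m$ in $G(F)$ kill it. It is the unit for
convolution (\cite{AG}, \cite[Appendix]{FG}): if $M$ is $K_m$-integrable,
then $\delta_m*M$ is concentrated in one degree, which depends only on $m$
and $n$, and
\begin{equation}\label{unit}
\delta_m*M\cong M
\end{equation}
functorially. We fix $m$, and normalize the grading so that this degree is
$0$.

Let $\Phi$ be the $W$-module generated by a vector $v$ with the relations
\begin{equation}\label{Phi}
X_{ij,r}v=0\quad(r\ge m),\qquad
P_{ij,r}v=\delta_{ij}\delta_{r,-1}v\quad(r\ge-m).
\end{equation}
It is the function $\exp(\res\tr X\,dz)$ on the lattice $z^{-m}M_n(\sO)$.
In other words, it is the Fourier transform of the delta function of $K_m$.
We cut it according to the order of the determinant.

\begin{lem}\label{cousin}
Put $\Phi_{-nm}=\Phi$. There are $W$-modules $\Phi_d$ of order $\ge d$, for
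$d\ge-nm$, and exact sequences
\begin{equation}\label{seq}
0\to\Phi_d\to\Phi_d[f_d^{-1}]\to\Phi_{d+1}\to0 .
\end{equation}
\end{lem}

\begin{proof}
The localization of a $W$-module at $f_d$ is a $W$-module by the Leibniz
rule. It is smooth, because $[P_{ij,r},f_d]$ is the coefficient of
$z^{d-r}$ in a cofactor of $X(z)$. Define $\Phi_{d+1}$ as the cokernel in
\eqref{seq}. We must check that $\Phi$ has order $\ge-nm$, and that $f_d$
is injective on $\Phi_d$.

Let $A=k[X_{ij,r}:r<m]$. Then $\Phi=A\otimes k[P_{ij,r}:r<-m]\,v$. The
filtration by the degree in $P$ is stable under all the $X_{ij,r}$. Those
with $r\ge m$ act by zero on the graded pieces, which are free $A$-modules.
In particular $\Phi$ has order $\ge-nm$.

The locus $\det=0$ in $M_n(\sO/z^e)$ has codimension $e$. Indeed, the
matrices with elementary divisors $z^{\mu_i}$, where
$e\ge\mu_1\ge\dots\ge\mu_n\ge0$, have codimension
$\sum(2i-1)\mu_i\ge\sum\mu_i$. Thus $f_{-nm},f_{-nm+1},\dots$ is a regular
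sequence in $A$. So $f_d$ is injective on
$$
A_d=\varinjlim_NA/(f_{-nm}^N,\dots,f_{d-1}^N),
$$
and $A_d[f_d^{-1}]/A_d=A_{d+1}$. By induction, $\Phi_d$ has an exhaustive
increasing filtration whose graded pieces are sums of copies of $A_d$.
Hence $f_d$ is injective on it.
\end{proof}

\begin{defn}\label{gauss}
Let $\gamma_d=(\Phi_d[f_d^{-1}])_G$ for $d\ge-nm$, and $\gamma_d=0$
otherwise. The $d$-th {\it Gau\ss\ sum} of $M$ is
$\Gamma_dM=\gamma_d*M$.
\end{defn}

Thus $\gamma_d$ is the function $\exp(\res\tr g\,dz)$ on the set of
$g\in z^{-m}M_n(\sO)$ with $\ord\det g=d$, as in \eqref{classical}.

We turn to the other side. For a matrix $Y$ with non-commuting entries, put
$\cdet Y=\sum_w{\rm sgn}(w)Y_{w(1)1}\cdots Y_{w(n)n}$. Write
\begin{equation}\label{cdet}
\cdet(\delta_{ij}T+E_{ij,-1})=\sum_{i=0}^nS_iT^{n-i},\qquad
S_i\in U(z^{-1}\g[z^{-1}]).
\end{equation}
The modes of the fields $S_i(z)$ are central, and they topologically
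generate the center \cite{FF}, \cite{CT}, \cite{CM}. We write
$L=\sum S_i(z)\partial^{n-i}$, and $L^*$ for its formal adjoint. A module
has central character \eqref{oper} if each $S_i(z)$ acts on it as $s_i$.

For such a character put $s_0=1$ and $a=\max_i(n-i-\ord s_i)$. Then
\begin{equation}\label{indicial}
L^*z^r=p(r)z^{r-a}+\text{higher order terms}.
\end{equation}
The polynomial $p$ is non-zero, since different $i$ contribute different
degrees in $r$. By Malgrange \cite{Ma}, $a=n+\Irr(\sigma)$, and $L$ has
index $0$ on $F$. The complex $L^*:F\to F$ is the de Rham complex of
$\sigma$, with the acyclic subcomplex generated by the operators of order
$\le n-2$ divided out. So $L$ and $L^*$ are bijective exactly when $\sigma$
has no non-zero horizontal section.

For $r\ll0$, the map $L^*:F/z^r\sO\to F/z^{r-a}\sO$ is bijective. Thus
$(z^r\sO,z^{r-a}\sO)$ is a good pair of lattices in Deligne's sense.

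\begin{defn}\label{eps}
We set $\epsilon(\sigma)=\det(z^{r-a}\sO/z^r\sO)$ for $r\ll0$. The lines
for different $r$ are identified by means of $L^*$. Explicitly,
$w_r=z^{r-a}\wedge\dots\wedge z^{r-1}$ is identified with
$p(r-1)w_{r-1}$.
\end{defn}

This is the $\epsilon$-line of \cite{BBE} for the form $dz$. We normalize
it to contribute to $\det H^1$, and not to its inverse. We can now state
the main theorem precisely.

\begin{thm}\label{main}
Let $M\ne0$ be a $K_m$-integrable $\widehat\g$-module with central
character $L$.
\begin{enumerate}
\item One has $a\le nm$, and $\Gamma_dM=0$ for $d<-a$.
\item There is a functorial isomorphism of graded $\widehat\g$-modules
$$
\Gamma_{-a}M\cong M\otimes\epsilon(\sigma)[nm-a].
$$
\item If $\sigma$ has no non-zero horizontal section, then $\Gamma_dM=0$
for $d>-a$.
\end{enumerate}
\end{thm}

\section{A Capelli Identity}

In this section $L=\sum S_i(z)\partial^{n-i}$ is the universal operator,
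formed from the currents $E$.

\begin{prop}\label{capelli}
One has
$$
c'(z)=L\,c''(z)\quad\text{in }B_P,\qquad
b''(z)=L^*b'(z)\quad\text{in }B_X .
$$
In $B$, for $u_1,u_2\in F$, one has
\begin{equation}\label{clifford}
\{c'(u_1),b''(u_2)\}=\res(u_2\,L^*u_1\,dz).
\end{equation}
\end{prop}

\begin{proof}
Since $c''$ commutes with $E$, the first identity amounts to the equality
of vectors
\begin{equation}\label{states}
c'=\cdet(\delta_{ij}T+E_{ij,-1})\,c''\quad\text{in }B_P .
\end{equation}

We first reduce to the point $P=1$. The space $B_P$ is a free module over
the ring of functions on $G(\sO)$, with coordinates $P_{ij,r}$, $r<0$. Let
$\mathfrak m$ be the ideal of the identity. By lemma \ref{split}, both
sides of \eqref{states} are killed by the $E'_{ij,r}$ with $r\ge0$. These
operators satisfy the Leibniz rule with respect to invariant vector fields
on $G(\sO)$.

Suppose that a vector killed by them lies in $\mathfrak m^NB_P$, with
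$N\ge1$. Its class in $\mathfrak m^NB_P/\mathfrak m^{N+1}B_P$ is a
polynomial of degree $N$ whose partial derivatives all vanish. So the class
is zero. By induction the vector lies in $\bigcap_N\mathfrak m^NB_P=0$. It
is therefore enough to prove \eqref{states} in
$$
B_P/\mathfrak mB_P=k[X_{ij,r}:r<0]\otimes\Lambda .
$$

The operators $T$ and $E_{ij,-1}$ preserve $\mathfrak mB_P$, because their
commutators with the modes $P_r$ are multiples of modes $P_{r-1}$. Put
$x_{ij}=X_{ij,-1}$. In the quotient, $c''$ becomes $1\otimes c$ and $c'$
becomes $\det(x)\otimes c$. Moreover
$$
E_{ij,-1}=x_{ji}+\partial_{ij}+\delta_{ij}J_{-1},\qquad
\partial_{ij}=\sum_h\sum_{s\ge0}X_{hi,-2-s}P_{hj,s}.
$$
Here $\partial_{ij}$ is a derivation of the polynomial ring, and
$\partial_{ij}x_{hl}=\delta_{jl}Tx_{hi}$. In $\Lambda$ one has
$$
J_{-1}c_{-1}|0\rangle=-c_{-2}|0\rangle+c_{-1}b_{-1}c_{-1}|0\rangle=-Tc .
$$
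So $T+J_{-1}$ kills $c$, and the factor $\Lambda$ drops out. It remains to
show that
$$
\cdet(\delta_{ij}T+x_{ji}+\partial_{ij})\cdot1=\det(x).
$$

Adjoin anticommuting constants $\eta_1,\dots,\eta_n$, and put
$$
\xi_j=\sum_i\eta_ix_{ji},\qquad D_j=\eta_jT+\sum_i\eta_i\partial_{ij}.
$$
Each $D_j$ is an odd derivation, and
$$
D_j\xi_h=\eta_j\,T\xi_h+\sum_i\eta_i\eta_jTx_{hi}
=\eta_j\,T\xi_h+T\xi_h\,\eta_j=0 .
$$
Therefore $(\xi_1+D_1)\cdots(\xi_n+D_n)\cdot1=\xi_1\cdots\xi_n$. The
coefficient of $\eta_1\cdots\eta_n$ gives the required identity.

We now know that $c'(u_1)=c''(L^*u_1)$. This gives \eqref{clifford} in
$B_P$, hence in $B$.

Finally, the substitution $X\mapsto P$, $P\mapsto-X$, $b\leftrightarrow c$
is an isomorphism $B_P\to B_X$ which sends $E_{ij}$ to $-E_{ji}$. It turns
the first identity into $b''=L_1b'$, where $L_1$ is a differential operator
whose coefficients are formed from $E$. Take the anticommutator with $c'$
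and compare with \eqref{clifford}. This shows that $L_1=L^*$.
\end{proof}

\section{The Gau\ss\ Sum: local calculation}

In this section we construct an exact functor which picks out the component
$\ord\det=d$. Let $Z=\oplus_jZ_j$ be a graded vector space with operators
$c'_r$ of degree $-1$.

\begin{defn}
We put
$$
\lambda_d(Z)=\varinjlim\Big(\cdots\to Z_j\xrightarrow{\ c'_{j-1-d}\ }
Z_{j-1}\xrightarrow{\ c'_{j-2-d}\ }Z_{j-2}\to\cdots\Big).
$$
\end{defn}

If $N$ is a $W$-module, this applies to $Z_j=N\otimes\Lambda_j$. The
currents $E,E'$ preserve the grading and commute with $c'$, so they act on
$\lambda_d(N\otimes\Lambda)$. The transition map is
\begin{equation}\label{transition}
c'_{j-1-d}=\sum_lf_l\otimes c_{j-1+l-d}.
\end{equation}
By \eqref{energy}, the term of index $l$ changes the energy by $d-l$.

\begin{lem}\label{kill}
If $N$ has order $\ge d+1$, then $\lambda_d(N\otimes\Lambda)=0$.
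\end{lem}

\begin{proof}
Take $y\in N$, and a basis vector $w\in\Lambda_j$ of energy $e$. Choose
$C\ge0$ with $f_ly=0$ for $l<d-C$. The $f_l$ commute, and those with
$l\le d$ are locally nilpotent. So there is an integer $q$ such that every
product of $q$ operators $f_l$ with $l\le d$ kills $y$.

Apply $R\ge q$ successive maps \eqref{transition} to $y\otimes w$, and
expand. In a non-zero term, fewer than $q$ indices satisfy $l\le d$. Each
of these raises the energy by at most $C$. Each other index lowers it by at
least $1$. The energy of the term is thus at most $e+qC-(R-q)$. For large
$R$ this is negative, so there is no such term.
\end{proof}

\begin{lem}\label{extract}
If $N$ has order $d$, then $\lambda_d(N\otimes\Lambda)=N_G$.
\end{lem}

\begin{proof}
We claim that $N_G\subset N\otimes\Lambda_d$. Let $R$ be the commutative
algebra generated by the coefficients of $\det X(z)^{\pm1}$ and by
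$f_d^{-1}$. Let $I\subset R$ be the ideal generated by the $f_l$ with
$l<d$. Filter $N$ by the kernels of the powers of $I$. This filtration is
exhaustive, and the induced filtration of $N\otimes\Lambda$ is stable under
$b'$ and $c'$.

Taking vacuum vectors is exact, so we may check the claim on the graded
pieces. There $\det X(z)$ is $z^d$ times an invertible power series. A
vector is then killed by $c'(\sO)$ and $b'(\sO)$ if and only if it is
killed by $c(z^d\sO)$ and $b(z^{-d}\sO)$. Such a vector has the form
$y\otimes|d\rangle$, which proves the claim.

Hence \eqref{restrict} identifies $N\otimes\Lambda_j$ with
$N_G\otimes\Lambda'_{j-d}$. We are reduced to the colimit of the maps
$c_{j-1}:\Lambda_j\to\Lambda_{j-1}$. These send $|j\rangle$ to
$|j-1\rangle$. Any other basis vector of $\Lambda_j$ contains a factor
$c_i$ with $i<j$, and so is killed after finitely many steps. The colimit
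is therefore $k$.
\end{proof}

\begin{lem}\label{fock}
Let $L$ be as in \eqref{oper}, and let $c'_r$ act on $\Lambda''$ as
$c''(L^*z^r)$. Then $\lambda_d(\Lambda'')=0$ for $d<-a$, and
$\lambda_{-a}(\Lambda'')=\epsilon(\sigma)$.
\end{lem}

\begin{proof}
By \eqref{indicial}, the map $c'_{j-1-d}$ is a linear combination of the
$c''_{j-1+l-d}$ with $l\ge-a$. If $d<-a$, every term lowers the energy, and
the colimit is zero.

If $d=-a$, the map is $p(j-1+a)c''_{j-1}$ plus terms which lower the
energy. As in the previous proof, a long enough product of the leading
terms kills any basis vector of positive energy. By induction on the
energy, every vector is eventually sent into one of the lines
$k|j\rangle$. On these lines the map is
$$
|j\rangle\mapsto p(j-1+a)\,|j-1\rangle ,
$$
which is bijective for $j\ll0$. So $|j\rangle\mapsto w_{j+a}$ identifies
the colimit with the line of definition \ref{eps}.
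\end{proof}

\section{The proof of the main Theorem}

Let $M$ be as in theorem \ref{main}. For a $W$-module $N$ put
$$
Z(N)=(N\otimes\Lambda)*M .
$$
This plays the part of the zeta integral. The fields $E$, $c'$ and $b''$
commute with $E'$, so they act on $Z(N)$. Besides its cohomological
grading, $Z(N)$ inherits the grading of $\Lambda$. Convolution commutes
with filtered colimits, so
$$
\lambda_dZ(N)=\lambda_d(N\otimes\Lambda)*M .
$$

\begin{lem}\label{start}
One has $Z(\Phi)=M\otimes\Lambda''$, in cohomological degree $0$. Here
$c'(u)$ acts as $c''(L^*u)$.
\end{lem}

\begin{proof}
By \eqref{Phi}, the coefficients of $z^l$ in $\det P(z)-1$ are locally
nilpotent on $\Phi$ for $l\le0$. So $\Phi\otimes\Lambda$ is a $B_P$-module.
It is generated by $v\otimes|0\rangle$. This vector is killed by $b''(\sO)$
and $c''(\sO)$, because $\det P(z)$ acts on $v$ as an invertible power
series. By lemma \ref{split},
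$$
\Phi\otimes\Lambda=\delta\otimes\Lambda'',
$$
where $\delta$ is the $\sD_G$-module generated by $v\otimes|0\rangle$.

Again by \eqref{Phi}, this vector is killed by the ideal of $K_m$. It is
also killed by $E_{ij,r}$ for $r\ge m$. Indeed, in each term
$X_{hi,s}P_{hj,r-1-s}$ the factors commute, and either $s\ge m$ or
$r-1-s\ge0$. So $\delta$ is a non-zero quotient of $\delta_m$, and hence
equals $\delta_m$. Now apply \eqref{unit} and proposition \ref{capelli}.
\end{proof}

The sequence \eqref{seq} gives a long exact sequence
\begin{equation}\label{les}
\cdots\to Z(\Phi_d)\xrightarrow{\ \alpha_d\ }\Gamma_dM\otimes\Lambda'
\to Z(\Phi_{d+1})\to Z(\Phi_d)[1]\to\cdots ,
\end{equation}
compatible with $E$, $c'$ and $b''$. Apply the exact functor $\lambda_d$.
It kills the third term, by lemma \ref{kill}. It turns the second term into
$\Gamma_dM$, by lemma \ref{extract}. Thus $\lambda_d(\alpha_d)$ is an
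isomorphism
\begin{equation}\label{key}
\lambda_dZ(\Phi_d)\cong\Gamma_dM .
\end{equation}
We also read off from \eqref{les} that
\begin{equation}\label{step}
\Gamma_dM=0\quad\Longrightarrow\quad Z(\Phi_{d+1})\cong Z(\Phi_d)[1].
\end{equation}

By lemmas \ref{start} and \ref{fock},
$\lambda_{-a}Z(\Phi)=M\otimes\epsilon(\sigma)\ne0$. Since $\Phi$ has order
$\ge-nm$, lemma \ref{kill} forces $a\le nm$.

We claim that
$$
Z(\Phi_d)=M\otimes\Lambda''[nm+d]\qquad\text{for }-nm\le d\le-a .
$$
For $d=-nm$ this is lemma \ref{start}. If it holds for some $d<-a$, then
$\Gamma_dM=0$ by \eqref{key} and lemma \ref{fock}. So it holds for $d+1$,
by \eqref{step}. This proves the claim and part (1). For $d=-a$,
\eqref{key} and lemma \ref{fock} give part (2).

For part (3), suppose that $L$ is bijective on $F$. By part (2),
$\Gamma_{-a}M$ has central character $L$. By \eqref{clifford}, the
operators
\begin{equation}\label{newfermions}
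c'(u),\qquad b''(L^{-1}u)\qquad(u\in F)
\end{equation}
satisfy the relations of $\Lambda$ on the source and on the target of
$\alpha_{-a}$. They act smoothly, because \eqref{indicial} shows that $L$
maps $z^r\sO$ onto $z^{r-a}\sO$ for $r\gg0$.

On the target they are $c'(u)$ and $b'(u)$, by proposition \ref{capelli}.
On the source they run through all the $c''(u)$ and $b''(u)$. So $\Lambda'$
and $\Lambda''$ are both irreducible under \eqref{newfermions}. There is an
isomorphism $\iota:\Lambda''\to\Lambda'$, unique up to a scalar, and
$\alpha_{-a}=\mu\otimes\iota$ for a linear map
$\mu:M[nm-a]\to\Gamma_{-a}M$. Since $\lambda_{-a}(\alpha_{-a})$ is
bijective, so is $\mu$. Hence $\alpha_{-a}$ is bijective, and
$Z(\Phi_{-a+1})=0$.

If $Z(\Phi_d)=0$, then $\Gamma_dM=0$ by \eqref{key}, and
$Z(\Phi_{d+1})=0$ by \eqref{step}. By induction, $\Gamma_dM=0$ for all
$d>-a$. This completes the proof of theorem \ref{main}.

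\section{The Gau\ss-Manin Determinant}

This section is independent of the preceding ones. We work in one of two
sheaf theories.
\begin{enumerate}
\item[(dR)] $K$ is a function field over $k$. Sheaves are holonomic
complexes with absolute connection, so the parameters in $K$ are also
differentiated. We write $\psi(h)$ for the exponential connection attached
to a function $h$.
\item[($\ell$)] $K$ has characteristic $p\ne\ell$. Sheaves are
constructible $\overline{\mathbb Q}_\ell$-complexes, $\psi(h)$ is the
Artin-Schreier sheaf, and $\Irr$ is the Swan conductor.
\end{enumerate}
An integral denotes a direct image with compact supports. We put
$\langle i\rangle=[i](i/2)$, so that
$\int_{\mathbb A^1}1=1\langle-2\rangle$, while
$\int_{\mathbb A^1}\psi=0$. Tate twists are trivial in case (dR).

Let $C/K$ be a smooth, projective, geometrically connected curve of genus
$g$. Let $D=\sum m_yy$ be an effective divisor supported on a set $\Sigma$
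of at least two rational points, and put $U=C-\Sigma$. Let $\Bun$ be the
stack of rank $n$ bundles on $C$ trivialized along $D$. Its quasi-compact
open substacks are quotients of schemes by unipotent groups. So the direct
images below exist and are bounded on such substacks.

For a sheaf $\sA$ on $\Bun$, define a sheaf $H^e\sA$ on
$U^{(e)}\times\Bun$ by
$$
H^e\sA(Q,M)=\int_{\phi:M\to M'}\sA(M').
$$
Here $\phi$ respects the trivializations and $\det\phi$ has divisor $Q$.
Let $\sV$ be a flat connection, or a lisse sheaf, of rank $n$ on $U$. Write
$\sV^{(e)}$ for its symmetric power on $U^{(e)}$. For an effective divisor
$Q$ on $U$, let $(\det\sV)_Q$ be the fibre of $(\det\sV)^{(\deg Q)}$ at
$Q$. We say that $\sA$ is an {\it eigensheaf} for $\sV$ if, for all $e$ and
$Q$,
\begin{equation}\label{eigen}
H^e\sA\cong\sV^{(e)}\boxtimes\sA\langle-e(n-1)\rangle,\qquad
\sA(M(Q))\cong(\det\sV)_Q\otimes\sA(M).
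\end{equation}
Hecke eigensheaves in the usual sense have these properties; cf.\
\cite[1.5]{FGV}.

Fix $x\in\Sigma$. Put $m=m_x$ and $\Sigma'=\Sigma-\{x\}$. Choose an integer
$h$ with the following properties: $h\ge m_y$ for all $y\in\Sigma'$;
$2h-1$ is invertible in $K$; and $2h-1$ exceeds the slopes of $\sV$ along
$\Sigma'$. Choose a function $f$ which is regular outside $\Sigma'$, has
poles of order $2h-1$ along $\Sigma'$, and is a local parameter at $x$. For
large $h$, any finite jet of $f$ at $x$ can be prescribed.

The Gau\ss\ sums at $x$ are
$$
\Gamma_d\sA(M)=\int_{\vartheta:M'\dashrightarrow M}
\psi(\res_x\tr\vartheta\,df)\otimes\sA(M').
$$
Here $\vartheta$ is an isomorphism away from $x$ which respects the
trivializations along $\Sigma'$. At $x$ it has a pole of order at most $m$,
and $\ord_x\det\vartheta=d$. The trace is computed in the trivializations
at $x$.

Put $\sV'=\sV\otimes\psi(-f)$, and let $Q$ be the divisor of zeros of $df$.
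Then $\deg Q=2g-2+2h|\Sigma'|$. The compactly supported cohomology of
$\sV'$ is concentrated in degree $1$. By the Euler characteristic formula,
its dimension is
$$
N=n\deg Q+a,\qquad a=n+\Irr_x(\sV).
$$
Define a line over $K$ by
\begin{equation}\label{epsx}
\epsilon_x(\sV)=\det H^1_c(U,\sV')\otimes(\det\sV')_Q^{-1}\,(N/2).
\end{equation}

\begin{thm}\label{global}
Let $\sA\ne0$ be an eigensheaf for $\sV$. Then $a\le nm$, one has
$\Gamma_d\sA=0$ for $d<-a$, and
$$
\Gamma_{-a}\sA\cong\sA\otimes\epsilon_x(\sV)\langle na-2n^2m\rangle .
$$
\end{thm}

We begin with Poisson summation. For $M,M'$ in $\Bun$, let $A(M,M')$ be the
space of maps $M\to M'$ which respect the trivializations. Such maps are
injective. Put
$$
A^\vee(M,M')=\Hom(M',M\otimes\omega(D)),\qquad
\rho(\theta)=\sum_{y\in\Sigma}\res_y\tr\theta .
$$

\begin{lem}\label{poisson}
On the part of $\Bun\times\Bun$ where $\deg M'-\deg M=e$, one has
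$$
\int_A1\cong\Big(\int_{A^\vee}\psi(\rho)\Big)\langle-2\chi\rangle,\qquad
\chi=ne+n^2(1-g-\deg D).
$$
\end{lem}

\begin{proof}
Let $V=M^\vee\otimes M'$. Over a quasi-compact open substack, take a large
effective divisor $D_1$. Consider the map of vector bundles
$$
\beta:V_0=H^0(V(D_1))\longrightarrow V_1=H^0\big(V(D_1)/V(-D)\big).
$$
The difference of the ranks is $\chi(V(-D))=\chi$. The identity matrix
along $D$ is a section $s$ of $V_1$, and $A=\beta^{-1}(s)$. By Serre
duality, $A^\vee=\ker({}^t\beta)$, and $\rho$ is the pairing with $s$.

Integrate $\psi(\xi(s-\beta\phi))$ over $(\phi,\xi)\in V_0\times V_1^\vee$.
Integrating first in $\xi$ gives
$(\int_A1)\langle-2\,{\rm rank}\,V_1\rangle$. Integrating first in $\phi$
gives $(\int_{A^\vee}\psi(\rho))\langle-2\,{\rm rank}\,V_0\rangle$.
Enlarging $D_1$ extends $\beta$ by an isomorphism of vector bundles, and
does not change the resulting identification. So these identifications
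extend over an exhaustion of the stack.
\end{proof}

\begin{proof}[Proof of theorem \ref{global}]
Raising the level along $\Sigma'$ is a pull-back along a torsor under a
unipotent group. It is fully faithful, and it commutes with $H^e$ and
$\Gamma_d$. So we may take $m_y=2h$ for $y\in\Sigma'$, with $\sA$ pulled
back from level $h$ at these points.

Let $\mathcal L$ be a line bundle trivialized along $D$, and let $s$ be a
rational section. The quantity
$$
\tilde f(\mathcal L)=\sum_{u\notin\Sigma'}\ord_u(s)f(u)
+\sum_{y\in\Sigma'}\res_y(f\,d\log s)
$$
is independent of $s$, by the residue theorem. It is Rosenlicht's
homomorphism from the generalized Jacobian to $\mathbb G_a$. The sheaf
$$
\sA'(M)=\sA(M)\otimes\psi(-\tilde f(\det M))
$$
is an eigensheaf for $\sV'$. Since $f(x)=0$, this twist commutes with
$\Gamma_d$. So it suffices to compute $\Gamma_d\sA'$.

Tensor both sides of lemma \ref{poisson} with $\sA'(M')$, and integrate
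over $M'$. By \eqref{eigen} and the K\"unneth formula, the left side
becomes
\begin{equation}\label{left}
\textstyle\bigwedge^eH^1_c(U,\sV')[-e]\otimes\sA'(M)\langle-e(n-1)\rangle .
\end{equation}

On the right side, let $t$ be a local parameter at $y\in\Sigma'$. The
vector group $t^hM_n(\sO_y)/t^{2h}M_n(\sO_y)$ acts by multiplying the
trivialization of $M'$ by $1+w$. This leaves $\sA(M')$ unchanged. It adds
$-\res_y\tr(w\,df)$ to $\tilde f(\det M')$, and it adds
$-\res_y\tr(\theta w)$ to $\rho$. The integrand is therefore multiplied by
$$
\psi\big(\res_y\tr((df-\theta)w)\big).
$$
The locus where this character is non-trivial is stable under the group.
Integrating over the group shows that it contributes zero.

On the complement, $\theta=\vartheta\,df$ with
$\vartheta\equiv1\bmod t^h$ along $\Sigma'$. In particular $\vartheta$ is
generically invertible. The group acts freely there, with the slice
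$\vartheta\equiv1\bmod t^{2h}$. On the slice
$\res_y\tr\theta=n\res_ydf=0$. Passing to the slices at all $y\in\Sigma'$
contributes $\langle-2n^2h|\Sigma'|\rangle$. Together with
$\langle-2\chi\rangle$, this makes
\begin{equation}\label{twist}
\langle-2ne+n^2\deg Q+2n^2m\rangle .
\end{equation}

Over $U$, the map $\vartheta$ is an injection $M'\to M(Q)$. Let $i\ge0$ be
its colength there, and let $d=\ord_x\det\vartheta\ge-nm$. Comparing
degrees gives
$$
e=n\deg Q-d-i .
$$
So the domain of integration has finitely many strata, indexed by $d$. The
integral over a stratum is the integral of $\Gamma_d\sA'$ over the
subsheaves of $M(Q)$ whose quotient has length $i$ and is supported in $U$.
It vanishes if $\Gamma_d\sA'=0$. For $i=0$ it is $\Gamma_d\sA'(M(Q))$.

Suppose that $\Gamma_{d'}\sA'=0$ for all $d'<d$. This is the case for
$d\le-nm$. Take $e=n\deg Q-d$. Then only the stratum $i=0$ can contribute.
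Hence \eqref{left} is isomorphic to $\Gamma_d\sA'(M(Q))$, twisted by
\eqref{twist}.

If $d<-a$, then $e>N$ and \eqref{left} is zero. By induction,
$\Gamma_d\sA'=0$ for all $d<-a$. If $d=-a$, then $e=N$. Using
$n\deg Q=N-a$, we obtain
$$
\Gamma_{-a}\sA'(M(Q))\cong\det H^1_c(U,\sV')(N/2)\otimes
\sA'(M)\langle na-2n^2m\rangle .
$$
This is non-zero, so $-a\ge-nm$. Finally, $\Gamma_{-a}$ commutes with
$M\mapsto M(Q)$. The second property in \eqref{eigen} now gives the stated
formula.
\end{proof}

\begin{remark}\label{ident}
We explain why \eqref{epsx} is the usual local factor. Apply the product
formula of \cite{BBE}, for the form $df$, to $\sV'$ and to
$\psi(-f)^{\oplus n}$, and take the quotient. The zeros of $df$ contribute
$(\det\sV)_Q$.

For large $h$, the points of $\Sigma'$ contribute nothing. Indeed, $\sV'$
is admissible there, so its local factor is given by the residue formula of
\cite{BE} (see \cite[\S5]{BBE}). Let $\Omega$ be a connection matrix of
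$\sV$ at $y$, and write its relative part as $b\,df$. The matrix $b$
vanishes to an order close to $2h$. Thus the only term of the formula which
involves $\Omega$ is
$$
\pm\res_y\tr(db\wedge df)=\pm\,d(\res_y\tr\Omega).
$$
This is zero by flatness.

For the trivial connection, theorem \ref{global} with $n=m=1$ identifies
$\epsilon_x$ with $H^1_c(\mathbb G_m,\psi)$, which is trivial. Hence
$\epsilon_x(\sV)$ is the $\epsilon$-connection of $\sV$ at $x$ for the form
$df$, normalized to be trivial when $\sV$ is.

Over a finite field the same deduction applies, with Laumon's product
formula \cite{La} and Deligne's formula for a very ramified twist
\cite{De}. For $U=\mathbb G_m$, $\sV$ tame at $\infty$, and $f$ the
coordinate, \eqref{epsx} is Laumon's cohomological expression for the local
constant, up to the Tate twist.
\end{remark}

\bibliographystyle{plain}
\renewcommand\refname{References}
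\end{document}
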